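# Polylogarithmic Error for Private All-Pairs Minimum Cut Values, and Tight Bounds for Distances in Sparse Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** All pairwise minimum cut values of a weighted $n$-vertex graph can be released under pure differential privacy with additive error $\mathrm{polylog}(n)/\varepsilon$. The best previous bound was $\widetilde O(\sqrt n/\varepsilon)$, under approximate privacy. The proof rests on a general theorem: for any finite family of Lipschitz queries, linear or not, packing lower bounds for pure privacy are tight up to polylogarithmic factors. The same method gives polylogarithmic error for single-source distances and error $\widetilde O(m^{1/4}/\varepsilon)$ for all-pairs distances in graphs with $m$ edges. The latter is optimal up to logarithmic factors.

## 1. Problems and results

Inputs are nonnegative edge-weight vectors, with no upper bound on the weights. Two inputs are neighbors if their $\ell_1$ distance is at most 1. *Error* means maximum additive error, with probability at least $1-\beta$. Throughout, $0<\varepsilon<1$ and $0<\beta,\delta<1/4$, and $\widetilde O$ hides factors polylogarithmic in $n,1/\beta,1/\delta$.

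### Minimum cut values

Given private weights $w$ on all pairs of an $n$-element set $V$, we must estimate the minimum $s$–$t$ cut value $\lambda_w(s,t)$ for all $s\ne t$.

Releasing the cuts themselves has optimal error $\widetilde\Theta(n)$ [5, 1]. For the values, Aamand, Chen, Dalirrooyfard, Mitrović, Silwal and Xu [2] recently proved an upper bound of $\widetilde O(\sqrt n/\varepsilon)$ under $(\varepsilon,\delta)$-DP and a lower bound of $\Omega(\log^{3/2}n)$. They pose this exponential gap as an open problem. They also ask whether $\sqrt n$ can be beaten even for one fixed source.

**Theorem 1.** *There is an $\varepsilon$-DP mechanism for all-pairs minimum cut values with error $O(\log^{13}(n/\beta)/\varepsilon)$.*

So the optimal error is $\log^{\Theta(1)}n$, for both versions of the problem and both notions of privacy.

### Shortest-path distances

In Sealfon's model [12], a connected undirected graph with $n$ vertices and $m$ edges is public, and its weights are private. For all-pairs distances, the following bounds are known.

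- Under pure DP, the error is $\widetilde O(n^{2/3}/\varepsilon)$ [4].
- Under approximate DP, Fan, Liu and Zou [9] obtain $n^{1/3+o(1)}/\varepsilon$, and $n^{1/4+o(1)}/\varepsilon$ on planar graphs, for neighbors differing in a single edge. They report that C. Deng obtained the first bound independently.
- Error $\widetilde\Omega(n^{1/4})$ is necessary for small constant privacy parameters, even on planar graphs ([3]; see also [9, Appendix A]).

The preprint arXiv:2407.06913 claims stronger bounds for general graphs. Following the later work [9], I treat that problem as open.

**Theorem 2.**

(a) *Distances from one source can be released under $\varepsilon$-DP with error $O(\log^{10}(n/\beta)/\varepsilon)$.*

(b) *All-pairs distances can be released under $\varepsilon$-DP with error $\widetilde O(\sqrt n/\varepsilon)$.*

(c) *All-pairs distances can be released under $(\varepsilon,\delta)$-DP with error $\widetilde O(\min\{m^{1/4},n^{1/3}\}/\varepsilon)$.*

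Planar graphs have $m\le 3n$. Hence the optimal error as a function of $m$ is $\widetilde\Theta(m^{1/4})$, and for the class of sparse graphs it is $\widetilde\Theta(n^{1/4})$.

### The general theorem

A mechanism $M$ on a metric space $(\mathcal X,\rho)$ is *$\varepsilon$-private* if always
$$\Pr[M(x)\in S]\le \mathrm e^{\varepsilon\rho(x,y)}\Pr[M(y)\in S].$$
This implies $\varepsilon$-DP. Let $F:\mathcal X\to\mathbb R^k$, $k\ge2$, have 1-Lipschitz coordinates, and put $\ell=\ln(k/\beta)$. Let $N(R,\alpha)$ be the maximum, over $x$, of the number of $\ell_\infty$-balls of radius $\alpha$ needed to cover the image $F(B(x,R))$ of the ball of radius $R$ around $x$.

**Theorem 3.**

(a) *If an $\varepsilon$-private mechanism has error at most $\alpha/2$ with probability at least $1/2$, then $\ln N(R,\alpha)\le\varepsilon R+\ln2$.*

(b) *Conversely, suppose $g\ge1$ and $\ln N(R,\alpha)\le gR/\alpha$ for all $R\ge\alpha$. Then some $O(g\ell^5/\alpha)$-private mechanism has error $O(\alpha\ell^2)$.*

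Part (a) is the standard packing bound. Converses for linear queries go back to Hardt and Talwar [11]. Part (b) assumes only the Lipschitz condition.

**Limitations.** These results concern error, not running time. Unlike the mechanisms of [2, 9], mine are not claimed to run in polynomial time. The powers of the logarithm are not optimized, and all-pairs distances in dense graphs remain open.

**Related methods.** The method resembles, and in its bootstrapping loosely draws on, the idea of Fan, Liu, Peng, Xu and Zou [8]: release an *amplified* version of the target, in which the large directions dominate, and make that release affordable by *bootstrapping*. In their work the amplifier is a matrix power, and each released cover lowers the sensitivity of the next query. Here the amplifier is the exponential of the current error vector. Each released description makes it stable over twice the distance, which pays for a description twice as long.

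I also use ideas from the inverse sensitivity mechanism (Johnson–Shmatikov; Asi–Duchi) and from boosting for queries (Dwork–Rothblum–Vadhan). Roth earlier related fat-shattering to the privacy of linear queries.

## 2. Standard tools

**Privacy [7].** Suppose the scores $u_z(x)$, for $z$ in a finite set $C$, are 1-Lipschitz in $x$. The exponential mechanism samples $z$ with probability proportional to $\mathrm e^{-\eta u_z(x)}$. It is $2\eta$-private. With probability $1-\beta$, its score exceeds the minimum by at most $\ln(|C|/\beta)/\eta$. Privacy parameters add under adaptive composition. By advanced composition, $r$ mechanisms that are each $\varepsilon/\sqrt{8r\ln(1/\delta)}$-DP are jointly $(\varepsilon,\delta)$-DP.

**Shattering [6, Theorems 3.6 and 12.8].** A set family of VC dimension $d$ on $n$ points has at most $(n+1)^d$ members (Sauer–Shelah).

A set $A\subseteq\mathbb R^k$ *$\alpha$-shatters* a set $Q$ of coordinates if there are thresholds $t_q$ such that, for every $\sigma\in\{\pm1\}^Q$, some $a\in A$ satisfies $\sigma_q(a_q-t_q)\ge\alpha$ for all $q\in Q$. Suppose $A$ lies in a cube of side $b\ge1$ and $\frac14$-shatters no more than $d$ coordinates. By the theorem of Alon, Ben-David, Cesa-Bianchi and Haussler, $A$ is covered by
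$$\exp\big(O((d+1)\ln^2(2kb))\big)\tag{1}$$
$\ell_\infty$-balls of radius 1.

**Cuts.** For a vector $z$ indexed by pairs of vertices, let $z(X)$ be its sum over pairs with exactly one end in $X$. Let $z[X]$ be the sum of $|z|$ over pairs with at least one end in $X$. Disjoint sets satisfy $\sum_i z[X_i]\le2\|z\|_1$. For $z\ge0$, submodularity and posimodularity state that
$$z(X)+z(Y)\ge z(X\cap Y)+z(X\cup Y),\qquad z(X)+z(Y)\ge z(X\setminus Y)+z(Y\setminus X).$$

Every $w\ge0$ has a *Gomory–Hu tree* $T$ on $V$ [10]. Deleting a tree edge $e=\{u,v\}$ gives a minimum $u$–$v$ cut, whose value we denote by $c(e)$. For every pair, $\lambda_w(s,t)$ is the least value on the tree path from $s$ to $t$. If several tree edges are deleted, each component $Z$ has $w(Z)$ at most the total value of its incident deleted edges. The relation $\lambda_w(u,v)\ge\tau$ is an equivalence relation; call its classes the *$\tau$-classes* of $w$.

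**Selecting a distribution [13].** Given $h$ candidate distributions and $O(\ln(h/\beta))$ samples from $\nu$, one can select a candidate that, with probability $1-\beta$, is within $\ell_1$ distance $3\,\mathrm{OPT}+0.01$ of $\nu$. Here $\mathrm{OPT}$ is the distance of the best candidate.

## 3. Proof of the general theorem

For part (a), take a maximal subset of $F(B(x,R))$ with pairwise distances greater than $\alpha$. It is an $\alpha$-cover. The balls of radius $\alpha/2$ around its points are disjoint, and each has probability at least $\mathrm e^{-\varepsilon R}/2$ under $M(x)$. The bound follows.

### 3.1 The amplifier

Given a public estimate $a\in\mathbb R^k$ and a temperature $\theta>0$, define a distribution on $[k]\times\{\pm1\}$ by
$$\mu_y(q,\chi)=\frac{\exp\big(\chi(F_q(y)-a_q)/\theta\big)}{\Phi_y},$$
where $\Phi_y$ is the normalizing sum. We also write $\mu_y$ for its marginal on $[k]$.

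If $\|F(y)-F(y')\|_\infty\le t$, then
$$\mathrm e^{-2t/\theta}\le\mu_y/\mu_{y'}\le \mathrm e^{2t/\theta},\qquad \|\mu_y-\mu_{y'}\|_1\le \mathrm e^{2t/\theta}-1.\tag{2}$$
If the bound $t$ holds only on a set of coordinates, then (2) holds after conditioning both distributions on that set.

An *oracle for $x$* takes $a$ and $\theta\ge\theta_0$ and returns a distribution $\hat\mu$ with $\|\hat\mu-\mu_x\|_1\le1/4$.

**Lemma 4.** *Given an estimate of $F(x)$ with error $E$, one can compute an estimate with error $O(\theta_0\ln k)$ using $O(\ln k\cdot\ln(2+E/\theta_0))$ oracle calls and no other access to $x$.*

*Proof.* Put $v_q=\mu_x(q,+1)-\mu_x(q,-1)$, and define $\hat v$ in the same way from $\hat\mu$. Let $u=\operatorname{sign}\hat v$, and replace $a$ by $a+\theta u/4$. This multiplies $\Phi_x$ by
$$\mathbb E_{\mu_x}\mathrm e^{-\chi u_q/4}\le1-\tfrac14\langle u,v\rangle+\tfrac1{16}.$$

Let $t=\|F(x)-a\|_\infty/\theta$ before the update, so that $t\le\ln\Phi_x\le t+\ln(2k)$. If $t\ge\ln(16k)$, then $\sum_q\min_\chi\mu_x(q,\chi)\le k/\Phi_x\le1/16$. Hence $\|v\|_1\ge7/8$ and
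$$\langle u,v\rangle\ge\|v\|_1-2\|v-\hat v\|_1\ge3/8.$$
So $\ln\Phi_x$ falls by at least $1/32$. If $t<\ln(16k)$, the new value of $\ln\Phi_x$ is at most $\ln(32k^2)+1/4\le z:=\ln(64k^2)$.

Thus, starting from $t\le2z$, we reach $t\le z$ after $\lceil64z\rceil$ updates. We can then halve $\theta$ and repeat. Start at the least $\theta=2^i\theta_0\ge E$ with $i\ge0$, and finish with $\theta=\theta_0$. ∎

### 3.2 The bootstrapped oracle

We now prove Theorem 3(b). Rescale $F$ and $\rho$ so that $\alpha=1$.

First add Laplace noise of scale $k$ to each coordinate and round to integers. This is 1-private. With probability $1-\beta/2$, the result $a_0$ has error at most $E=k\ln(2k/\beta)+1$. Let
$$\mathcal Y=\{y:\|F(y)-a_0\|_\infty\le E\}.$$
If $\mathcal Y$ is empty, output $a_0$. Otherwise set
$$L=\lceil\log_2k\rceil,\qquad \zeta=\frac1{48(L+2)},\qquad\theta_0=1/\zeta.$$
Fix an oracle call $(a,\theta)$.

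**Descriptions.** For $0\le j\le L$ we construct a map $c_j$ on $\mathcal Y$ with $\exp(O(g\ell^22^j))$ possible values and the following property. If $j=L$ or $\rho(y,y')\le3\cdot2^j$, then
$$c_j(y)=c_j(y')\ \Longrightarrow\ \|\mu_y-\mu_{y'}\|_1\le12\zeta.\tag{3}$$

Let $c_L(y)=\lfloor F(y)\rfloor$. Then (2) gives (3).

For $j<L$, cover $F(B(y,3\cdot2^j))$ by at most $\exp(3g2^j)$ unit balls. For each center $z$, let $D_z=\{q:|z_q-F_q(y)|>2\}$. Draw $\lceil(3g2^j+1)/\zeta\rceil$ independent coordinates from $\mu_y$. By a union bound, with positive probability they meet every $D_z$ that has $\mu_y(D_z)>\zeta$. Fix one such list. Let $c_j(y)$ be this list together with the values $\lfloor F_q(y)\rfloor$ on it. Each entry takes $O(\ell)$ bits, which gives the stated count.

To check (3), let $z$ be a center within distance 1 of $F(y')$. On the common list, $|z_q-F_q(y)|\le2$. Therefore $\mu_y(D_z)\le\zeta$. The set
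$$D=\{q:|F_q(y)-F_q(y')|>3\}$$
is contained in $D_z$, so $\mu_y(D)\le\zeta$. By symmetry, $\mu_{y'}(D)\le\zeta$. Conditioning on the complement of $D$ moves each distribution by at most $2\zeta$. By (2), the conditioned distributions differ by at most $\mathrm e^{6\zeta}-1\le8\zeta$. This proves (3).

**Selection.** The maps $c_j$ depend only on public information. Put $\mathcal Y_{-1}=\mathcal Y$. For $j=0,\dots,L$, partition $\mathcal Y_{j-1}$ according to $c_j$. Choose a nonempty part $\mathcal Y_j$ with probability proportional to
$$\exp\big(-\eta\,\rho(x,\mathcal Y_j)\big),\qquad\eta=Cg\ell^2,$$
where $C$ is a large constant. Finally, return $\mu_y$ for a fixed point $y\in\mathcal Y_L$.

**Privacy.** The distance to a fixed set is 1-Lipschitz, so each selection is $2\eta$-private. Lemma 4 makes $O(\ell^2)$ calls, and hence $O(\ell^3)$ selections. The whole mechanism is $O(g\ell^5)$-private.

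**Accuracy.** Suppose $x\in\mathcal Y$. The best score at step $j$ is $\rho(x,\mathcal Y_{j-1})$. For large $C$, with probability $1-\beta/2$, every selection in every call satisfies
$$\rho(x,\mathcal Y_j)\le\rho(x,\mathcal Y_{j-1})+2^j/4.$$
So there are points $y_j\in\mathcal Y_j$ with $\rho(x,y_j)\le2^j$.

Both $y_j$ and $y_{j+1}$ lie in $\mathcal Y_j$, and they are at distance at most $3\cdot2^j$. Hence (3) applies to them. It also applies to $y_L$ and $y$, while (2) applies to $x$ and $y_0$. Summing along $x,y_0,\dots,y_L,y$ gives
$$\|\mu_x-\mu_y\|_1\le12\zeta(L+2)=1/4.$$
Lemma 4 now gives error $O(\theta_0\ln k)=O(\ell^2)$. ∎

**Corollary 5.** *Let $g_0\ge1$. Suppose that for all $x,R,\alpha$, the set $F(B(x,R))$ $\alpha$-shatters at most $g_0R/\alpha$ coordinates. Then there is an $\varepsilon$-private mechanism with error $O(g_0\ell^9/\varepsilon)$.*

*Proof.* The set lies in a cube of side $2R$. For $\alpha\le R\le k\alpha$, (1) gives $\ln N(R,\alpha)=O(g_0\ell^2R/\alpha)$. For larger $R$, a grid gives the same bound. Apply Theorem 3(b) with $\alpha=\Theta(g_0\ell^7/\varepsilon)$. ∎

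## 4. Bounding shattering: single-source distances

Distances and cut values are homogeneous in the weights, so it suffices to consider $\alpha=1$. In this section and the next, $K\ge1$ queries are 1-shattered by inputs $w_\sigma$, $\sigma\in\{\pm1\}^K$, with $\|w_\sigma-w_0\|_1\le R$. Necessarily $R\ge1$. We may assume $R\le n^2$, since otherwise $K\le R$.

**Lemma 6.** *Assign each $\sigma$ a signature of at most $b$ bits. Suppose that whenever $\sigma$ and $\sigma'$ have equal signatures, at most $K/8$ of the queries increase by 2 or more from $w_\sigma$ to $w_{\sigma'}$. Then $K=O(b+1)$.*

*Proof.* Applying the hypothesis in both directions shows that vectors with equal signatures differ in at most $K/4$ places. A Hamming ball of that radius has at most $2^{0.82K}$ points. Thus $2^K\le2^{b+1}2^{0.82K}$. ∎

**Lemma 7.** *Let a rooted tree carry $M$ marks on its vertices, counted with multiplicity, and let $D>0$. There is a set $H$ of at most $2M/D+2$ vertices, containing the root, such that every component left after deleting $H$ has fewer than $D$ marks and at most two neighbors in $H$.*

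*Proof.* Repeatedly select a deepest vertex whose remaining subtree has at least $D$ marks, and remove that subtree. Add the root. Close the selected set under lowest common ancestors, which at most doubles its size. Each component now has one neighbor above it and at most one below it. ∎

Call the vertices of $H$ *hubs* and the components *clusters*.

**Proof of Theorem 2(a).** Mark the $K$ targets in a shortest-path tree of $w_\sigma$, and apply Lemma 7 with $D=K/(16R)$. The signature lists the $O(R)$ hubs and the integer parts of their distances from the source. Each distance is within $R$ of its value under $w_0$, so $O(R\log n)$ bits suffice.

Suppose $\sigma'$ has the same signature. For a target $t$, let $P_t$ be the path to $t$ from the last hub on its path in the tree of $w_\sigma$. The hub's distance changes by less than 1. So if the distance of $t$ increases by 2 or more, then $|w_{\sigma'}-w_\sigma|$ sums to at least 1 on $P_t$.

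Each edge lies on fewer than $D$ of the paths $P_t$, so there are at most $2RD=K/8$ such targets. Lemma 6 gives $K=O(R\log n)$, and Corollary 5 completes the proof. ∎

## 5. Minimum cut values

Theorem 1 follows from Corollary 5 and the next proposition.

**Proposition 8.** *For minimum cut queries, $K=O(R\log^4n)$.*

The signature will record a few Gomory–Hu cuts. Recording them in full would take too many bits. Lemmas 9 and 10 record only the relevant part, for moderate and for very large cut values respectively. Lemma 11 transfers information from the recorded cuts to the others. All descriptions are for a decoder who knows $w_0$ and $R$.

### 5.1 Three lemmas

**Lemma 9.** *Let $w\ge0$, let $d\ge1$ be an integer, and suppose $w(Z)\le2\tau d$. Let $U\subseteq Z$ be nonempty and meet at most $d$ of the $\tau$-classes of $w$. Put*
$$b=d+\big\lceil(w-w_0)[Z]/\tau\big\rceil.$$
*Given $\tau$, some set $U^+$ with $U\subseteq U^+\subseteq Z$ can be described in $O(b\log^2n)$ bits.*

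*Proof.* Choose representatives $u_1,\dots,u_p\in U$ of the $(\tau/4)$-classes of $w_0$ that meet $U$. In a Gomory–Hu tree of $w_0$, we can separate them by deleting $p-1$ edges, each of value less than $\tau/4$. This gives parts $Y_i\ni u_i$ with total $w_0$-weight at most $p\tau/4$ between different parts. Hence
$$\sum_iw(Y_i\cap Z)\le w(Z)+2\big(p\tau/4+(w-w_0)[Z]\big)\le2\tau b+p\tau/2.$$
At least $p-d$ of the $u_i$ share a $\tau$-class of $w$ with another representative. For these, $w(Y_i\cap Z)\ge\tau$. It follows that $p\le6b$.

Let $S$ be the union of these $p$ classes of $w_0$, and put $U^+=Z\cap S$. This set belongs to the family
$$\{X\cap S:\ w_0(X)\le2\tau b\}.$$
Suppose the family shatters $h$ points. Then $\lceil\log_2n\rceil$ such sets $X$ separate all $h$ points from one another. The atoms they generate have $w_0$-values summing to at most $4\tau b\lceil\log_2n\rceil$. At least $h-p$ of the points share a class with another of the points, so their atoms have value at least $\tau/4$. Thus $h=O(b\log n)$.

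Describe $b$, the representatives, and the index of $U^+$ in the family. Sauer–Shelah gives the bound. ∎

For distinct vertices $y,t$, call a set $X$ *nearly minimum for $v$* if
$$y,v\in X,\qquad t\notin X,\qquad w_0(X)\le\lambda_{w_0}(v,t)+2R.$$
Let $S(y,t)$ be the set of vertices $v$ for which such an $X$ exists. The decoder knows this set.

**Lemma 10.** *Let $\|w-w_0\|_1\le R$ and $\lambda_w(y,t)>13R$. Let $X$ be a minimum $v$–$t$ cut of $w$ with $v,y\in X$ and $t\notin X$. Then $v\in S(y,t)$, and $X\cap S(y,t)$ can be described in $O(\log n)$ bits.*

*Proof.* Cut values under $w$ and $w_0$ differ by at most $R$, so $X$ is nearly minimum for $v$. By Sauer–Shelah, it suffices to show that nearly minimum sets cannot shatter three vertices $v_1,v_2,v_3\in S(y,t)$.

Suppose they do. Let $X_i$ be nearly minimum for $v_i$. Let $Z_i$ be nearly minimum for some $z_i$, and contain $v_i$ but neither of the other two vertices. Since $X_i\cup Z_i$ separates $z_i$ from $t$, submodularity shows that $Y_i=X_i\cap Z_i$ satisfies
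$$w_0(Y_i)\le\lambda_{w_0}(v_i,t)+4R.$$

Now use the standard three-set inequality
$$\sum_iw_0(Y_i)\ge w_0(Y_1\cap Y_2\cap Y_3)+\sum_iw_0\Big(Y_i\setminus\bigcup_{j\ne i}Y_j\Big).$$
It holds edge by edge, because the membership patterns $111,100,010,001$ have pairwise Hamming distance 2. The four sets on the right contain $y,v_1,v_2,v_3$ respectively, and none contains $t$. Hence $\lambda_{w_0}(y,t)\le12R$, which contradicts $\lambda_w(y,t)>13R$. ∎

For the third lemma, let $T$ be a tree on $V$, and assign each vertex $v$ a subtree $T_v\ni v$. For a tree edge $e$, an *$e$-cut* assigns every vertex to one of the two sides of $e$. Each $v$ with $e\notin T_v$ must be assigned to the side on which it lies in $T$. Let $m_z(e)$ be the minimum $z$-value of an $e$-cut.

The *part between* two distinct tree edges is the component incident to both after they are deleted.

**Lemma 11.** *Let $w,w'\ge0$, put $\Delta=w'-w$, and fix a family of disjoint vertex sets $C$. There are numbers $\delta_C\ge0$ with $\sum_C\delta_C\le2\|\Delta\|_1$ such that*
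$$m_{w'}(e)-m_w(e)\le m_{w'}(f)-m_w(f)+\delta_C$$
*whenever the part between $e$ and $f$ is contained in $C$.*

*Proof.* Root $T$, and identify an $e$-cut with the set assigned below $e$. For $z\ge0$, let $X_e$ be an inclusion-minimal optimal $e$-cut.

If $e$ is below $f$, then $X_e\cap X_f$ is an $e$-cut and $X_e\cup X_f$ is an $f$-cut. Submodularity and minimality give $X_e\subseteq X_f$. If neither edge is below the other, then $X_e\setminus X_f$ is an $e$-cut and $X_f\setminus X_e$ is an $f$-cut. Posimodularity and minimality give $X_e\cap X_f=\varnothing$.

So for each $v$, the edges $e$ with $v\in X_e$ form a path from the root to some vertex $\pi(v)$. The set $X_e$ is the preimage under $\pi$ of the subtree below $e$. If the part between $e$ and $f$ lies in $C$, the two cuts treat alike every pair with no end in $\pi^{-1}(C)$. Hence
$$|\Delta(X_e)-\Delta(X_f)|\le\Delta[\pi^{-1}(C)].$$

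Apply this to $z=w+t\Delta$ for $t\in[0,1]$. There are finitely many cuts and their values are linear in $t$, so the map $\pi_t$ can be chosen piecewise constant. Apart from finitely many $t$, the derivative of $m_z(e)$ is $\Delta(X_e)$. Integrate, and take
$$\delta_C=\int_0^1\Delta[\pi_t^{-1}(C)]\,dt.$$
The preimages are disjoint, which bounds the sum. ∎

### 5.2 The signature

Fix $\sigma$, and let $T$ be a Gomory–Hu tree of $w=w_\sigma$. For each query $q=\{s,t\}$, choose an edge $e_q$ of minimum value on its tree path. Mark $s$, $t$ and both ends of $e_q$. Lemma 7 with $D=K/(64R)$ gives $O(R)$ hubs.

A *link* is a tree path between two hubs with no hub in its interior. Each cluster has at most two neighboring hubs. Therefore the links are edge-disjoint, there are $O(R)$ of them, and the following hold.

**(F1)** An edge on no link has one side contained in a cluster.

**(F2)** The part between two edges of a link is contained in a cluster, and contains no edge of another link.

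Let $\tau_i=2^{i-3}$, and let $I=O(\log n)$ be least with $2\tau_I>13R$. The *scale* of a tree edge $e$ is
$$0\ \text{ if }c(e)<\tfrac14,\qquad i\in[I]\ \text{ if }\tau_i\le c(e)<2\tau_i,\qquad\infty\ \text{ otherwise.}$$

On each link, and for each $i\in\{0,\dots,I,\infty\}$, declare the first and last edges of scale at most $i$ to be *key*, if they exist. There are $J=O(R\log n)$ key edges. A *segment* is a maximal nonempty run of non-key edges on a link. The key edges at its two ends are its *guards*.

**(F3)** The scale of a guard is at most the scale of every edge in its segment.

Indeed, a non-key edge of scale $i$ lies between the first and last edges of scale at most $i$. No edge of larger scale between those two can be key.

The signature has three parts.

**(S1)** Record the key edges, their scales, and the integer parts of their values. Also record how each key edge splits the set $W$ of endpoints of key edges. For this it suffices to give the tree on $W$ formed by the links, with each segment replaced by one edge. Each value is within $R$ of the corresponding value of $\lambda_{w_0}$, so this part takes $O(J\log n)$ bits.

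**(S2)** For each $i\in[I]$ for which key edges of scale at most $i$ exist, delete those edges from $T$. Consider a component $Z$ incident to $d$ deleted edges. Then $w(Z)\le2\tau_id$. Let $U$ consist of the vertices of $Z$ joined within $Z$ to an endpoint of a deleted edge by a tree path with all values at least $\tau_i$. This set meets at most $d$ of the $\tau_i$-classes. Record the set $U^+$ from Lemma 9.

The components are identified by their intersections with $W$. For fixed $i$, the parameters $b$ of Lemma 9 sum to $O(J+R/\tau_i)$. So this part takes $O((JI+R)\log^2n)=O(R\log^4n)$ bits.

**(S3)** Consider each key edge of scale $\infty$ and each ordering $(a,b)$ of its ends. Let $X$ be the side containing $a$. Record $y$ and $X\cap S(y,b)$ for $y=a$. If a segment ends at $a$, do the same with $y$ equal to its other end. By (F3), $\lambda_w(y,b)>13R$, so Lemma 10 applies. This part takes $O(J\log n)$ bits.

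The total length is $O(R\log^4n)$.

### 5.3 Comparing two inputs with the same signature

Let $w'=w_{\sigma'}$ have the same signature, with tree $T'$ and edge values $c'$. A vertex $v$ *respects* a key edge $A$ if it lies with the same endpoint of $A$ in both $T-A$ and $T'-A$. By (S1), every vertex of $W$ respects every key edge.

**(F4)** If $v$ respects $A$, and the $T$-path from $v$ to another key edge $B$ passes through $A$, then $v$ respects $B$.

Indeed, in both trees $A$ separates $v$ from $B$. So $v$ lies on the same side of $B$ as the endpoints of $A$.

**Lemma 12.** *Let $A=\{a,b\}$ be a key edge, and let $v$ lie on the side of $a$ in $T$. Suppose the $T$-path $P$ from $v$ to $a$ has no edge of scale 0. Then $v$ respects $A$ if either*

(i) *$c(A)\le c(f)$ for every $f\in P$, or*

(ii) *some minimum-value edge of $P$ lies in a segment guarded by $A$.*

*Proof.* In both cases, every edge of $P$ has scale at least that of $A$. In case (ii) this uses (F3).

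Suppose $A$ has finite scale, and let $i$ be the larger of that scale and 1. All values on $P$ are at least $\tau_i$. Follow the path from $v$ until it reaches a key edge of scale at most $i$, possibly $A$ itself. This shows that $v\in U\subseteq U^+$ for its component in (S2). The same set $U^+$ lies in the corresponding component of $T'$. So $v$ respects $A$.

Suppose $A$ has scale $\infty$. If (i) holds, let $f=A$ and $y=a$. Otherwise let $f$ be the edge in (ii), and let $y$ be the end of its segment other than $a$. In either case, $f$ has minimum value on the path from $v$ to $b$, and its side containing $v$ also contains $y$. By Lemma 10, $v\in S(y,b)$. So (S3) records the side of $A$ on which $v$ lies. ∎

**Proof of Proposition 8.** Put $\Delta=w'-w$, so $\|\Delta\|_1\le2R$. Let $T_v$ be the smallest subtree of $T$ containing $v$ and all key edges that $v$ does not respect. Apply Lemma 11 to these subtrees and the clusters of $T$.

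Call a cluster $C$ *bad* if $\Delta[C]\ge1$ or $\delta_C\ge1$. There are at most $8R$ bad clusters. So at most $8RD=K/8$ queries have a mark in a bad cluster. By Lemma 6, it suffices to prove that every other query $q=\{s,t\}$ satisfies
$$\lambda_{w'}(q)<\lambda_w(q)+2.\tag{4}$$

Call $q$ *local* if some set $X$, contained in a cluster $C$, separates $s$ from $t$ and has $w(X)\le\lambda_w(q)+1/2$. Then $C$ contains $s$ or $t$, so $C$ is not bad. Since $w'(X)\le w(X)+\Delta[C]$, (4) follows. Assume from now on that $q$ is not local, and let $P$ be its path in $T$.

*Case 1: $P$ has an edge of scale 0.* Let $f$ be the first such edge, starting from $s$. By (F1), it lies on a link.

Suppose $f$ is in a segment. By (F3), its guard on the side of $s$ has scale 0, so $P$ does not cross that guard. The part between the guard and $f$ then contains $s$, excludes $t$, and has value less than $1/2$. By (F2), $q$ is local, a contradiction.

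So $f$ is key, and $s$ respects it by Lemma 12(i). In the same way, the last scale-0 edge of $P$ is key and $t$ respects it. By (F4), $t$ respects $f$. Hence $f$ separates $s$ from $t$ in $T'$, and $\lambda_{w'}(q)\le c'(f)<1/4$.

*Case 2: $P$ has no edge of scale 0, and $e_q$ is key.* Both $s$ and $t$ respect $e_q$ by Lemma 12(i). Hence
$$\lambda_{w'}(q)\le c'(e_q)<c(e_q)+1=\lambda_w(q)+1.$$

*Case 3: $P$ has no edge of scale 0, and $e=e_q$ is not key.* By (F1), $e$ lies in a segment. Let $B$ and $A$ be its guards on the sides of $s$ and $t$, respectively.

The segment has no edge of scale 0. Otherwise $B$ would have scale 0 and would not be on $P$. The part between $B$ and $e$ would then separate $s$ from $t$ with value less than $c(e)+1/4$, making $q$ local.

The path from $s$ to $A$ follows $P$ through $e$ and then follows the segment. It therefore has a minimum-value edge in the segment. By Lemma 12(ii), $s$ respects $A$. By (F2) and (F4), $s$ respects every key edge on the $t$-side of $e$. Thus $e\notin T_s$, and symmetrically $e\notin T_t$.

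Every $e$-cut therefore separates $s$ from $t$. The cut $T-e$ is itself an $e$-cut. Hence
$$\lambda_{w'}(q)\le m_{w'}(e),\qquad m_w(e)\le\lambda_w(q).$$

The endpoints of $A$ have $T_v=\{v\}$, so every $A$-cut separates them. The cut $T'-A$ is an $A$-cut, by the definition of the subtrees $T_v$. Hence
$$m_w(A)\ge c(A),\qquad m_{w'}(A)\le c'(A)<c(A)+1.$$

Let $C$ be the cluster containing the part between $e$ and $A$. It contains a marked endpoint of $e$, so $\delta_C<1$. Lemma 11 gives
$$\lambda_{w'}(q)-\lambda_w(q)\le m_{w'}(A)-m_w(A)+\delta_C<2.$$

This proves (4), Proposition 8 and Theorem 1. ∎

## 6. All-pairs distances

Let $F(w)$ be the vector of all distances $d_w(s,t)$. By Theorem 2(a) and composition, the distances from a public set $H$ of at most $r$ vertices can be released with error $\widetilde O(r/\varepsilon)$ under pure DP, or $\widetilde O(\sqrt r/\varepsilon)$ under approximate DP. From these estimates $\hat d$, define
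$$U_{\{s,t\}}=\min_{v\in H}\big(\hat d(v,s)+\hat d(v,t)\big).\tag{5}$$

Also release $\tilde w$ by adding Laplace noise of scale $2/\varepsilon$ to every weight and clipping at zero. This costs $\varepsilon/2$. With probability $1-\beta/2$,
$$\|\tilde w-w\|_\infty\le B:=(2/\varepsilon)\ln(2m/\beta).$$

### 6.1 The bounds in terms of $n$

We use random hubs as in [4]. With high probability, a random set $H$ of size $r$ meets a fixed shortest path of every pair whose path has more than $h=\widetilde O(n/r)$ edges. Output the smaller of (5) and the least $\tilde w$-length of a path with at most $h$ edges.

The error is at most $hB$ plus twice the error of $\hat d$. Taking $r\approx n^{1/2}$ proves Theorem 2(b). Taking $r\approx n^{2/3}$ proves the $n^{1/3}$ bound in Theorem 2(c).

### 6.2 The bound $m^{1/4}$

We build a second oracle for Lemma 4. Its covering and truncation steps follow the approach of [9], with the pairs weighted by the amplifier.

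The initial estimate $F(\tilde w)$ has error $nB$. We will have $\theta_0\ge1/\varepsilon$, so Lemma 4 makes at most $Q=\mathrm{polylog}(n/\beta)$ calls. Set
$$\varepsilon_1=\frac{\varepsilon}{6Q},\quad\delta_1=\frac{\min\{\delta,\beta\}}{6Q},\quad r=\lceil\sqrt m\rceil,\quad\Lambda=2\ln r,\quad\theta_0=100(\Lambda+3)\Gamma.$$
Here $\Gamma$ is $\sqrt r/\varepsilon$ times a sufficiently large polylogarithmic factor.

Let $\mathcal W$ be the set of nonnegative vectors whose entries are multiples of $1/(n\varepsilon)$ and within $B+1/\varepsilon$ of those of $\tilde w$. Then $\ln|\mathcal W|=\widetilde O(m)$. When $\|\tilde w-w\|_\infty\le B$, some $\hat w\in\mathcal W$ satisfies $\|F(\hat w)-F(w)\|_\infty\le1/\varepsilon$.

Fix a call $(a,\theta)$ with $\theta\ge\theta_0$.

**Step 1: cover.** For $q=\{s,t\}$, define
$$\kappa_q(v)=\frac{d_w(s,v)+d_w(v,t)-d_w(s,t)}{\Gamma}\ge0,\qquad\kappa_q(H)=\min_{v\in H}\kappa_q(v),$$
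with $\kappa_q(\varnothing)=\infty$. Let
$$\gamma_H(v)=\mathbb E_{q\sim\mu_w}\Big[\mathrm e^{-\kappa_q(v)}\min\{1,\mathrm e^{\kappa_q(H)-\Lambda}\}\Big].$$
Start with $H=\varnothing$. For $r$ rounds, add a vertex $v$ chosen with probability proportional to $\gamma_H(v)^{\ln(nr/\delta_1)}$.

The function $\ln\gamma_H(v)$ is $(8/\Gamma)$-Lipschitz in $w$. So this step is $(\varepsilon_1,\delta_1)$-DP by advanced composition. Except with probability $\delta_1$, every chosen vertex has at least $1/\mathrm e$ times the maximum value of $\gamma_H$.

Fix $q$, and consider the bracket evaluated at the chosen vertices. In the first round with $\kappa_q(v)\le\Lambda/2$, if there is one, it is at most 1. In every other round it is at most $\mathrm e^{-\Lambda/2}=1/r$. So the chosen values of $\gamma$ sum to at most 2. Since $\gamma_H$ decreases as $H$ grows, the final set satisfies
$$\gamma_H(v)\le2\mathrm e/r\quad\text{for every }v.\tag{6}$$

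**Step 2: truncate.** Release (5) under $(\varepsilon_1,\delta_1)$-DP. Except with probability $\delta_1$,
$$|U_q-F_q(w)-\Gamma\kappa_q(H)|\le\Gamma\quad\text{for every }q.\tag{7}$$
Define
$$G_q(y)=\min\{F_q(y),\ U_q-(\Lambda+2)\Gamma\},$$
and let $\nu_y$ be the amplifier with $G$ in place of $F$. By (7), $\|G(w)-F(w)\|_\infty\le(\Lambda+3)\Gamma\le\theta/100$. By (2), $\nu_w\le\mathrm e^{0.02}\mu_w$ and $\|\nu_w-\mu_w\|_1\le0.021$.

**Step 3: sample.** Draw $M=O(\ln(|\mathcal W|/\delta_1))=\widetilde O(m)$ independent samples from $\nu_w$. Use them to select a distribution from $\{\mu_y:y\in\mathcal W\}$, and return it.

**Accuracy.** We have $\|\mu_{\hat w}-\mu_w\|_1\le0.021$. Except with probability $3\delta_1$, the output is therefore within $3(0.042)+0.01+0.021<1/4$ of $\mu_w$.

**Privacy of Step 3.** Assume (6) and (7) hold for $w$, and let $w'$ be a neighbor. If $\kappa_q(H)\le\Lambda$, the second term in the definition of $G_q$ is at most $F_q(w)-\Gamma$. Hence $G_q(w')=G_q(w)$.

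For any other $q$, let $P_q$ be a shortest path under whichever of $w,w'$ gives the smaller distance. Then
$$|G_q(w')-G_q(w)|\le\sum_{f\in P_q}|w'_f-w_f|.$$
The $w$-length of $P_q$ is at most $F_q(w)+1$, so all its vertices have $\kappa_q(v)\le1$. By (6), a fixed edge lies on these paths for a set of pairs of $\mu_w$-mass at most $2\mathrm e^2/r$. Therefore
$$\mathbb E_{\nu_w}|G_q(w')-G_q(w)|\le16/r.$$

Put $\xi=\chi(G_q(w')-G_q(w))/\theta$. Under $\nu_w$ we have $|\xi|\le1/\theta$ and $\mathbb E\xi^2\le16/(r\theta^2)$. The privacy loss of one sample is
$$\ln(\nu_w/\nu_{w'})=-\xi+\ln\mathbb E\,\mathrm e^{\xi}\le-(\xi-\mathbb E\xi)+\mathbb E\xi^2.$$
Let $V_0=16M/(r\theta^2)=\widetilde O(r/\Gamma^2)$. By Bernstein's inequality, except with probability $\delta_1$ the total loss is at most
$$V_0+O\Big(\sqrt{V_0\ln(1/\delta_1)}+\ln(1/\delta_1)/\theta\Big)\le\varepsilon_1.$$

**Composition.** Let $o$ be the output of Steps 1 and 2, which is $(2\varepsilon_1,2\delta_1)$-DP. For every $w$ and every earlier transcript, (6) or (7) fails with probability at most $2\delta_1$. For an event $S$, let $p'(o)$ be its conditional probability under $w'$ given $o$. Then
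$$\Pr_w[S]\le\mathbb E_w\min\{1,\mathrm e^{\varepsilon_1}p'(o)\}+3\delta_1\le\mathrm e^{3\varepsilon_1}\Pr_{w'}[S]+5\delta_1.$$

So the $Q$ calls and the release of $\tilde w$ are together $(\varepsilon,\delta)$-DP. With probability $1-\beta$ all calls are accurate, and Lemma 4 gives error $O(\theta_0\log n)=\widetilde O(m^{1/4}/\varepsilon)$. This completes the proof of Theorem 2. ∎
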